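\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{subsection}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\A{\mathbb A}
\def\Qb{\overline{\mathbb Q}}
\def\bG{\mathbf G}\def\bH{\mathbf H}\def\bJ{\mathbf J}\def\bN{\mathbf N}\def\bT{\mathbf T}
\def\bF{\mathbf F}\def\bE{\mathbf E}\def\bL{\mathbf L}
\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cZ{\mathcal Z}\def\cM{\mathcal M}
\def\cF{\mathcal F}\def\cA{\mathcal A}\def\fK{\mathfrak K}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Res}{Res}
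\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Mant}{Mant}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\Igs}{Igs}
\def\EP{\mathrm{EP}}

\begin{document}
\title[The Kottwitz conjecture in endoscopic form]{The Kottwitz conjecture in endoscopic form for classical local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
We prove an endoscopic form of the Kottwitz conjecture, including the action of the Weil group, for basic local Shimura varieties of classical type. These include the simple Rapoport--Zink spaces of EL and PEL type, in particular the Siegel spaces of every genus, and the spaces of spinor type. There is no restriction on $p$, on the ramification or on the signature. A Weil element $w$ acts on the transfer of a stable character of an endoscopic group $(H,s)$ by $\tr r(s\,\varphi(w))$, where $\varphi$ is the Fargues--Scholze parameter \emph{for $H$}. The proof uses no local Langlands correspondence. The usual form of the conjecture follows when such a correspondence is available and agrees with that of Fargues--Scholze.

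\tableofcontents

\section*{Introduction}

Rapoport--Zink spaces, and more generally local Shimura varieties \cite{SW}, are expected to realize the local Langlands correspondence in their cohomology. Let $G$ be a connected reductive group over $\Q_p$ and $\mu$ a minuscule cocharacter with reflex field $E$. Let $b\in B(G,-\mu)$ be the basic element and $G_b$ the corresponding inner form. These data define a tower $(\cM_K)_K$ of rigid spaces of dimension $d=\langle2\rho_G,\mu\rangle$, and a representation $r=r_{-\mu}$ of $\widehat G\rtimes W_E$. Put $\Lambda=\Qb_\ell$, with $\ell\ne p$. For a representation $\rho$ of $G_b(\Q_p)$ of finite length,
\[
\Mant(\rho)=\sum_{i,j}(-1)^{i+j+d}\varinjlim_K\operatorname{Tor}_j^{G_b(\Q_p)}\big(H^i_c(\cM_K,\Lambda)(\tfrac d2),\rho\big)
\]
is a virtual representation of $G(\Q_p)\times W_E$. For $\pi$ irreducible and $w\in W_E$, let $m_w(\rho,\pi)$ be the trace of $w$ on the multiplicity space of $\pi$ in $\Mant(\rho)$. It is additive in $\rho$.

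Let $\varphi$ be a cuspidal parameter, that is, a discrete one which is trivial on $SL_2$. The members $\pi$ of its packets should be labelled by representations $\tau_\pi$ of the centralizer $S_\varphi$.

\begin{conj}[Kottwitz, see \cite{Rap}]
For $\rho\in\Pi_\varphi(G_b)$,
\[
\Mant(\rho)=\sum_{\pi\in\Pi_\varphi(G)}\pi\boxtimes\Hom_{S_\varphi}(\tau_\pi^\vee\otimes\tau_\rho,\ r\circ\varphi).
\]
\end{conj}

In the EL case \cite{HT,Far,Shi} the packets are singletons. Otherwise one must decide which summand of $r\circ\varphi$ goes with which pair $(\pi,\rho)$. Nguyen \cite{Ngu} did this for unramified unitary similitude groups over $\Q_p$ of odd rank $N$ and signature $(1,N-1)$. The other signatures are treated in \cite{BMN,BMHN}, the group $GSp_4$ in \cite{Ham}, and unitary and orthogonal groups, for $p>2$ and under unramifiedness assumptions, in \cite{Pen}; see also \cite{BM,ShW}. These arguments rest on the endoscopic classification for the group in question. For arbitrary $G$, Hansen, Kaletha and Weinstein \cite{HKW} compute the character of $\Mant(\rho)$ on elliptic elements, without the Weil group. Fu \cite{Fu} and Kazhdan--Varshavsky \cite{KV} deduce that Fargues--Scholze packets have stable and endoscopic combinations. They do not relate the Weil action to the parameters of the endoscopic groups. We establish this relation for all classical data.

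We call $(G,\mu)$ \emph{classical} if the following conditions hold.
\begin{enumerate}
\item[$\bullet$] $\mu$ is non-trivial on every $\Q_p$-simple factor of $G_{\rm ad}$.
\item[$\bullet$] $G_{\rm der}=\prod_i\Res_{F_i/\Q_p}G_i$, where $G_i$ is a form of $SL_N$, $Sp_N$, $Spin_N$ or $SO_N$, not of triality type.
\item[$\bullet$] For $G_i$ of the last two kinds, either the non-trivial components of $\mu$ in $\Res G_i$ are all of vector type, or $G_i$ is a form of $SO_N$ and they are all of half-spin type.
\end{enumerate}
An endoscopic datum is a triple $(H,s,\eta)$ with $\eta:{}^LH\to{}^LG$. Locally we take $s\in Z(\widehat H)^\Gamma$, where $\Gamma=\Gal(\Qb_p/\Q_p)$. A transfer factor for $G$ then determines one for $G_b$ (\S\ref{transfer}). We call a supercuspidal representation $\pi$ of $G(\Q_p)$ \emph{endoscopically cuspidal} if, on the elliptic set, its character is a sum of transfers of stable linear combinations of supercuspidal characters of elliptic endoscopic groups. By the endoscopic character identities, the representations in the conjecture have this property.

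\begin{thmA}
Let $(G,\mu)$ be classical and $\pi$ endoscopically cuspidal. Let $(H,s,\eta)$ be an elliptic endoscopic datum with $s^2=1$. Let $S$ be a stable virtual character of $H(\Q_p)$ whose constituents all have Fargues--Scholze parameter $\varphi_H$. Let $\pi_S$ and $\rho_S$ be virtual representations of $G(\Q_p)$ and $G_b(\Q_p)$ whose characters on the elliptic sets are the transfers of $S$. Then, for every $w\in W_E$,
\[
m_w(\rho_S,\pi)=(-1)^d\,\tr r\big(s\cdot\eta\varphi_H(w)\big)\,[\pi_S:\pi].
\]
\end{thmA}

The restriction $s^2=1$ costs nothing under the following condition.
\begin{enumerate}
\item[(Q)] For every elliptic maximal torus $T\subset G$, the group $\widehat T^\Gamma$ is generated by $Z(\widehat G)^\Gamma$ and its elements of order $2$.
\end{enumerate}
It holds for general linear, unitary, special orthogonal and $GSpin$ groups, and for the groups of PEL type (Lemma \ref{Q}). Under (Q) the $\rho_S$ span all elliptic characters of $G_b(\Q_p)$, by \cite{Art96,Han}. Theorem A then determines the $\pi$-part of $\Mant(\rho)$ for every $\rho$.

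\begin{thmB}
Let $(G,\mu)$ be classical and satisfy {\rm(Q)}, with $G$ an extended pure inner form of its quasi-split form. Let $\varphi$ be cuspidal. Assume that:
\begin{enumerate}
\item[(i)] the packets of $\varphi$ for $G$, $G_b$ and the endoscopic groups $H_s$, $s\in S_\varphi$, exist, consist of supercuspidal representations, and have the labelling and character identities of \cite{Kal};
\item[(ii)] the members of the packet of $H_s$ have Fargues--Scholze parameter $\varphi_s$, where $\varphi=\eta\varphi_s$.
\end{enumerate}
Then, for $\pi\in\Pi_\varphi(G)$ and $\rho\in\Pi_\varphi(G_b)$, the multiplicity space of $\pi$ in $\Mant(\rho)$ is $\Hom_{S_\varphi}(\tau_\pi^\vee\otimes\tau_\rho,r\circ\varphi)$. If $\Pi_\varphi(G)$ contains every irreducible representation of $G(\Q_p)$ with the Fargues--Scholze parameter of $\rho$, there are no other terms, and the Kottwitz conjecture holds.
\end{thmB}

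\begin{rems}\leavevmode
\begin{enumerate}
\item[$\bullet$] All the hypotheses of Theorem B hold for Weil restrictions of unitary and odd special orthogonal groups over any $p$-adic field, by \cite{Art13,Mok,KMSW,Ish,Moe} and \cite[\S1.3]{DHKZ2}. Here one accepts the endoscopic classification, with its dependence on the twisted weighted fundamental lemma. Theorem A does not depend on it.
\item[$\bullet$] Take the Siegel tower, $G=GSp_{2g}$. By \cite{Xu,Moe}, a representation is endoscopically cuspidal if its restriction to $Sp_{2g}$ has a cuspidal parameter in Arthur's correspondence. For $H=G(Sp_{2a}\times SO_{2g-2a})$ split and $a<g$, the trace in Theorem A is, up to the labelling of the half-spin representations, that of
\[
\mathrm{spin}\otimes(\mathrm{spin}^+-\mathrm{spin}^-).
\]
This has virtual dimension $0$. So these contributions cannot be seen by any formula which forgets the Weil group.
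\item[$\bullet$] We do not prove (ii), which is left open for $GSp_{2g}$, $g\geq3$, in \cite{DHKZ2}. For these groups Theorem B is conditional. All our identities are in Grothendieck groups, and types $E_6$ and $E_7$ are not treated.
\end{enumerate}
\end{rems}

The proof compares two computations of the trace of $w$ on the cohomology of a compact Shimura variety. The first uses the Igusa stack of \cite{DHKZ2}. Against a cuspidal test function only the basic stratum contributes, and we count its fixed points by lifting them to special points. The second starts at the good primes, where \cite{KSZ} gives a sum over endoscopic groups. We continue each summand to the whole Galois group, using Shimura varieties attached to the endoscopic groups themselves, and evaluate it at $w$. This requires local--global compatibility with the correct multiplicities (Proposition \ref{galois}), which we deduce from a polynomial identity between Hecke operators (Proposition \ref{eigen}). Finally we isolate a single $\kappa$-orbital integral.

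The idea of separating the summands by global endoscopy comes from \cite{Ngu,BMN}, and that of passing from good to bad primes by Chebotarev's theorem from \cite{SS}. The construction of Galois traces with a Steinberg place follows \cite{KrS}. The combination of the spectral action with \cite{HKW} is due to \cite{Fu,KV}.

\smallskip\noindent\emph{Conventions.}
We fix $\Lambda\simeq\C$ and embeddings of $\Qb$ into $\C$ and $\Qb_p$. Test functions are measures. Uniformizers correspond to geometric Frobenius elements, and transfer factors have the matching normalization $\Delta_D$ of \cite{KS}. We write $\varphi_\pi$ for the Fargues--Scholze parameter of $\pi$; for unramified $\pi$ it is the Satake parameter.

\section{Geometric data}

\subsection{Local Shimura varieties and Hecke operators}\label{hecke}
In this subsection $G$ is any connected reductive group over $\Q_p$, and $n=\dim r$. We use the following results of \cite{FS} on $D_{\rm lis}(\Bun_G)$. The strata are denoted $i_a$, for $a\in B(G)$.
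\begin{enumerate}
\item[(a)] An object is universally locally acyclic (ULA) if and only if its stalks are admissible, if and only if its $R\Hom$ from every compact object is perfect. The Hecke operators $T_W$ preserve compact and ULA objects, commute with extension of coefficients, and have adjoints $T_{W^\vee}$ (VII.7, IX.2).
\item[(b)] The ring $\cZ$ of functions on the stack of parameters acts and commutes with the $T_W$. The resulting parameters are compatible with twisting, products, maps inducing isomorphisms of adjoint groups, parabolic induction and the functors $i_{a!}$ (IX.5--IX.7).
\item[(c)] Perfect complexes on the stack of parameters act, extending the Hecke operators and their Weil actions (X.1).
\end{enumerate}

Let $\cG$ be the Grothendieck group, tensored with $\Lambda$, of the objects which are both compact and ULA. It has the basis $i_{a!}\rho$, with $\rho$ irreducible, and it is the direct sum of subspaces $\cG_\varphi$ indexed by semisimple parameters. For $w\in W_E$, split $T_rA$ into generalized eigenobjects of $w$ and put
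\[
T_wA=\sum_\alpha\alpha\,[(T_rA)_\alpha].
\]
By \cite[IX.3]{FS}, $m_w(\rho,\pi)$ is the coefficient of $i_{1!}\pi$ in $T_wi_{b!}\rho$. Let $z_w\in\cZ$ be the function $\varphi\mapsto\tr r(\varphi(w))$.

A test function is \emph{cuspidal} if its non-elliptic regular orbital integrals vanish. Equivalently, it has trace zero on all properly induced representations \cite{Kaz}. For $a$ basic, let $\cC(G_a)$ be the space of cuspidal functions on $G_a(\Q_p)$, modulo those whose traces all vanish.

\begin{lem}\label{transpose}
Let $T$ be $T_w$ or some $T_W$. Let $a'$ be basic and $f\in\cC(G_{a'})$. The linear form
\[
\rho\longmapsto\tr(f\mid i_{a'}^*Ti_{a!}\rho)
\]
is zero if $a$ is not basic. If $a$ is basic, it equals $\tr\rho(T^*f)$ for a unique $T^*f\in\cC(G_a)$.
\end{lem}

\begin{proof}
Let $f$ have level $K$. By adjunction, the $K$-invariants in question are $R\Hom(P,i_{a!}\rho)$ for a compact object $P$. A direct sum of irreducible representations from distinct Bernstein components is admissible. So by (a) these complexes vanish outside finitely many components.

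Let $M$ be a Levi subgroup of $G_a$ and $\sigma$ an irreducible representation of it. Let $X(M)$ be the torus of unramified characters, and $\rho_\chi$ the representation induced from $\sigma\otimes\chi$. The family $(\rho_\chi)$ is admissible over the ring $\mathcal O(X(M))$. Apply (a) with these coefficients. The value of our form on $\rho_\chi$ is then the specialization of a trace on a perfect complex, so it is a regular function of $\chi$.

Suppose that $a$ is not basic or that $M\neq G_a$. Then $\dim X(M)>\dim X(G)$. The irreducible $\tau$ with $\tr\tau(f)\ne0$ lie in finitely many $X(G)$-orbits \cite[\S3]{BDK}. If the form is non-zero on $\rho_\chi$, then by (b) the parameter of $i_{a!}\rho_\chi$ is that of such a $\tau$. The map from $\chi$ to this parameter has finite fibres, as one sees from the eigenvalues of a power of Frobenius. So the regular function is non-zero only on a set of dimension at most $\dim X(G)$, and it vanishes. The lemma now follows from the trace Paley--Wiener theorem \cite{BDK}.
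\end{proof}

Thus $T_w$, $T_W$ and $\cZ$ act by transposition on the linear forms on $\bigoplus_a\cC(G_a)$. Every identity between them on $\cG$ remains true there. A linear form on $\cC(G_a)$ is \emph{stable} if it depends only on stable orbital integrals.

\begin{lem}\label{hkw}
Let $W$ be irreducible with highest weight $\lambda$. The stable orbital integrals of $T_W^*f$ are those of $f$ multiplied by $(-1)^{\langle2\rho_G,\lambda\rangle}\dim W$.
\end{lem}

\begin{proof}
Apply \cite[Theorem 6.5.2]{HKW} to the inner forms of $G$, and pass to contragredients. Up to the stated sign, the character of $i_{a'}^*T_Wi_{a!}\rho$ at a strongly regular elliptic $g$ is $\sum_\beta\dim W[\beta]\,\Theta_\rho(g_\beta)$. Here $g_\beta\in G_a(\Q_p)$ is the stable conjugate of $g$ whose invariant is given by the weight $\beta$. For each $\beta$, the map $g\mapsto g_\beta$ is a bijection between the conjugacy classes in two corresponding stable classes. Conclude by the Weyl integration formula.
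\end{proof}

\begin{prop}\label{eigen}
Let $X$ be a linear form on $\cC(G_b)$ such that $X'=T_rX$ is stable. Suppose that $T_wX=\frac\lambda nX'$ for some $\lambda\in\Lambda$. Then $(z_w-\lambda)^{n!}X'=0$.
\end{prop}

\begin{proof}
Put $D=T_w-\frac1nz_wT_r$ and $N=n!$. Fix $\varphi$. Let $\alpha_1,\dots,\alpha_n$ be the eigenvalues of $r(\varphi(w))$, and $n_\alpha$ the multiplicity of $\alpha$ among them.

Base change the stack of parameters to the completion of $\cZ$ at $\varphi$. By Hensel's lemma, the tautological bundle attached to $r$ splits there as $\bigoplus_\alpha\mathcal V_\alpha$. The summand $\mathcal V_\alpha$ has rank $n_\alpha$, and the characteristic polynomial of $w$ on it reduces to $(t-\alpha)^{n_\alpha}$. The objects defining $\cG_\varphi$ are killed by a power of the maximal ideal. So by (c) the Schur functors of the $\mathcal V_\alpha$ act on them; they are direct summands of Hecke operators. Hence $\cG_\varphi$ is a module over
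\[
R\Big(\prod_\alpha GL_{n_\alpha}\Big)\otimes\Lambda\ \subset\ \Lambda[x_1^{\pm1},\dots,x_n^{\pm1}].
\]
In this module $T_w$ acts as $\sum\alpha_jx_j$, and a symmetric polynomial $P$ acts as the Hecke operator of the virtual representation $P(r)$. In particular all these operators commute.

Let $\bar\alpha$ be the mean of the $\alpha_j$. Then $D$ is a root of
\[
\prod_{\sigma\in\mathfrak S_n}\Big(t-\sum_j(\alpha_j-\bar\alpha)x_{\sigma(j)}\Big)=t^N+\sum_{k\ge1}c_kt^{N-k}.
\]
As a polynomial in the $\alpha_j$ and the $x_j$, the coefficient $c_k$ is symmetric in each set of variables. It has degree $k$ in $x$ and vanishes at $x=(1,\dots,1)$. It is therefore a sum of terms $z\,T_{P(r)}$, where $z\in\cZ$, the polynomial $P$ is symmetric and homogeneous, and $P(1,\dots,1)=0$. This expression does not depend on $\varphi$, so the identity holds on all of $\cG$.

By Lemma \ref{hkw}, each such $T_{P(r)}$ kills stable forms. Hence $D^NX'=0$. On the other hand $DX=\frac1n(\lambda-z_w)T_rX$, so
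\[
0=D^NX'=n^{-N}(\lambda-z_w)^NT_r^NX'.
\]
Apply $T_{r^\vee}^N$. By Lemma \ref{hkw} again, $T_{r^\vee}^NT_r^NX'=n^{2N}X'$.
\end{proof}

\subsection{Shimura varieties}\label{shimura}
Let $\bF\subset\Qb$ be a totally real field different from $\Q$. We assume that $\bF_v=\Q_p$ at the place $v$ given by our embedding. We consider Shimura data $(\bG,\mathbf X)$ of abelian type such that $\bG=\Res_{\bF/\Q}\bG_0$, the centre of $\bG(\R)$ is compact, and the Hodge cocharacter $\mu$ is trivial outside the factor given by $\bF\subset\Qb$. Then $\bG$ is anisotropic, the varieties $\Sh_K$ are projective, and
\[
\Sh(\C)=\bG(\Q)\backslash\mathbf X\times\bG(\A_f).
\]
Let $\bE$ be the reflex field and $G=\bG_{0,v}$. Write $\bG(\A_f)=G(\Q_p)\times\bG(\A_f^v)$. For an algebraic representation $\xi$ and $x\in\Gal(\Qb/\bE)$, put
\[
L(x,f)=\sum_i(-1)^i\tr\big(x\times f\mid H^i(\Sh,\mathcal L_\xi)\big).
\]
This is a continuous function of $x$.

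By \cite[\S1.2]{DHKZ2} there is a cohomologically smooth stack $\Igs_{K^p}$, with a map $\bar\pi$ to $\Bun_{\bG_{\Q_p}}$. The pullback of $\bar\pi$ to the flag variety $\mathcal F\ell$ is the Hodge--Tate period map $\pi_{HT}:\Sh_{K^p}\to\mathcal F\ell$. These objects are Hecke equivariant and functorial in the Shimura datum.

Let $C$ be a spherical completion of $\C_p$, and choose an isomorphism $C\simeq\C$ over $\Qb$. Let $Y_{K^p}$ be the fibre of $\bar\pi$ at the $C$-point $b$, and $Y=\varprojlim Y_{K^p}$. The group $J_f=G_b(\Q_p)\times\bG(\A_f^v)$ acts on $Y$.

\begin{prop}\label{basic}
The cohomology $H^*(Y,\mathcal L_\xi)$ is admissible. For $f_v\in\cC(G)$ and $w\in W_E$,
\[
L(w,f_vf^v)=(-1)^d|w|^{-d/2}\tr\big((T_w^*f_v)f^v\mid H^*(Y,\mathcal L_\xi)\big).
\]
\end{prop}

\begin{proof}
Choose a lattice $\mathcal L$ in $\mathcal L_\xi$. The sheaf $\mathcal L/\ell^m$ is trivialized by shrinking $K^p$, so it comes from $\Igs_{K^p}$. Since $\pi_{HT}$ is proper, $\bar\pi$ is proper onto its open image. As its source is smooth, $\cF_m=R\bar\pi_!(\mathcal L/\ell^m)$ is ULA \cite[IV.2]{FS}. There is a Hecke and Weil equivariant isomorphism
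\[
R\Gamma(\Sh_{K^p},\mathcal L/\ell^m)\simeq i_1^*T_r\cF_m[-d](-\tfrac d2).
\]
For constant coefficients this is the abelian type version \cite[\S1.4]{DHKZ2} of \cite[Theorem IV]{DHKZ1}. The general case follows by descent from a smaller $K^p$.

By (a), ULA objects are the linear exact functors from compact objects to perfect complexes. So the system $(\cF_m)$ is the reduction of a ULA object with integral coefficients. Let $\cF$ be the resulting object over $\Lambda$. The traces on the two sides above agree modulo every $\ell^m$, so $\cF$ computes $L(w,f)$. At the places above $p$ other than $v$, the sheaf is supported on the trivial bundle. Taking invariants there, we regard $\cF$ as a sheaf on $\Bun_G$.

Filter $\cF$ by the $i_{a!}i_a^*\cF$, and decompose each stalk into Bernstein components. These have finite length, and only finitely many contribute, as in the proof of Lemma \ref{transpose}. All of this is respected by $f^v$. By Lemma \ref{transpose} only $a=b$ contributes, and $i_b^*\cF=R\Gamma(Y_{K^p},\mathcal L_\xi)$.
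\end{proof}

\subsection{The basic locus}\label{fixed}
We need much less than the $p$-adic uniformization theorem \cite{ShW}, and we prove what we need for every $p$.

\begin{lem}
The space $Y$ is a profinite set. It is a finite union of orbits $\Gamma_i\backslash J_f$, with $\Gamma_i$ discrete and cocompact.
\end{lem}

\begin{proof}
In this proof $\cM_{K_p}$ and $G_b$ refer to the whole group $\bG_{\Q_p}$. By the fibre product description, $Y_{K^p}\times\cM_{K_p}$ is a $G_b(\Q_p)$-torsor over the basic locus, an open subspace of $\Sh_{K_pK^p}$.

Define the rank of a point as the residual transcendence degree plus the relative rational rank of its field over $C$. Points of $\Sh_{K_pK^p}$ have rank at most $d$, and so do those of the torsor. Over any complete extension of $C$, the space $\cM_{K_p}$ has points of relative rank $d$. Hence every point of $Y_{K^p}$ has rank $0$, and it is $C$-rational because $C$ is spherically complete. Now $Y_{K^p}$ is a fibre of $\pi_{HT}$, so it is a spatial diamond. It has no specializations, and is therefore a profinite set. By Proposition \ref{basic}, compact open subgroups of $J_f$ have finitely many orbits on $Y$.

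For $y\in Y_{K^p}$, the map $\{y\}\times\cM_{K_p}\to\Sh_{K_pK^p}$ is a morphism of smooth rigid spaces. Its non-empty classical fibres are rigid spaces, and they are torsors under the stabilizer of $y$. So this stabilizer is discrete. As $K^p$ acts freely on $Y$, the stabilizers in $J_f$ are discrete.
\end{proof}

Let $\delta\in G(\Q_p)$ be strongly regular elliptic, with centralizer $T$. A stable conjugate $\delta'\in G_b(\Q_p)$ has an invariant $\inv_b(\delta,\delta')\in B(T)=X_*(T)_\Gamma$, which determines its conjugacy class \cite[\S3]{HKW}. For $\kappa\in\widehat T^\Gamma$ and a function $f'$ on $G_b(\Q_p)$, put
\[
O^\kappa_\delta(f')=\sum_{\delta'}\langle\inv_b(\delta,\delta'),\kappa\rangle\,O_{\delta'}(f').
\]
The $T$-fixed points $x(\mu_T)$ of $\mathcal F\ell$ are indexed by the conjugates $\mu_T\in X_*(T)$ of $\mu$. The bundle attached to $x(\mu_T)$ comes from the $T$-bundle of class $-\mu_T$. It is basic, since $T$ is elliptic. So $\delta$ acts on it as an element $\delta[\mu_T]\in G_b(\Q_p)$, defined up to conjugacy, with $\inv_b(\delta,\delta[\mu_T])=-\mu_T$. We obtain an isomorphism
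\begin{equation}\label{fibre}
Y\simeq\pi_{HT}^{-1}(x(\mu_T)),
\end{equation}
equivariant for $T(\Q_p)\times\bG(\A_f^v)$. By reversing the modification, every elliptic maximal torus of $G_b$, with any choice of $\mu_T$, arises in this way.

For a maximal torus $\bT\subset\bG$, let $\fK(\bT)$ be the usual finite group of endoscopic characters \cite[\S4]{Kot86}. We write $\tau$ for Tamagawa numbers.

\begin{prop}\label{count}
Let $f'\in\cC(G_b)$. Suppose that $f^v$ is supported on strongly regular elements at some prime different from $p$. Then
\[
\tr\big(f'f^v\mid C^\infty(Y)\big)=\tau(\bG)\sum_{\gamma_0}\frac1{\vol\bT(\R)}\sum_{\kappa\in\fK(\bT)}A_\kappa\,O^\kappa_{\gamma_0}(f^v).
\]
Here $\gamma_0$ runs over representatives of the strongly regular stable classes in $\bG(\Q)$ which are elliptic at $\infty$ and at $v$, and $\bT$ is its centralizer. The number $A_\kappa$ is a linear combination of the orbital integrals of $f'$ in the stable class of $\gamma_0$. If $\kappa$ is represented by a Galois-invariant element of $\widehat\bT$ with $\kappa^2=1$, and $h\in\mathbf X$ factors through $\bT_\R$, then
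\[
A_\kappa=\mu_h(\kappa)\,O^\kappa_{\gamma_0}(f').
\]
\end{prop}

\begin{proof}
By the trace formula for compact quotients, the trace is
\[
\sum_\gamma\vol(Y^\gamma)\,O_\gamma(f'f^v),
\]
where $\gamma=(\delta',\gamma^v)$ runs over the conjugacy classes of $J_f$ with a fixed point. Such classes are closed, because the $\Gamma_i$ are cocompact. So $\delta'$ is semisimple. Since $f'$ is cuspidal, we may assume that $\delta'$ lies in an elliptic maximal torus.

By \eqref{fibre}, $Y^\gamma$ is the set of points of $\Sh(\C)$ above $x(\mu_T)$ which are fixed by the corresponding element $g=(\delta,\gamma^v)$ of $\bG(\A_f)$. A point $[h_1,a]$ is fixed by $g$ if and only if $\gamma_1=aga^{-1}$ lies in $\bG(\Q)$ and fixes $h_1$. If the orbital integral is non-zero, $\gamma_1$ is strongly regular, and $h_1$ factors through its centralizer $\bT_1$. By functoriality for the special pair $(\bT_1,h_1)$, we have
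\[
\pi_{HT}[h_1,a]=x(a_v^{-1}\mu_{h_1}a_v).
\]
So $Y^\gamma$ is a union of copies of $\bT_1(\Q)\backslash\bT_1(\A_f)$. They are indexed by the $\bG(\Q)$-classes of pairs $(\gamma_1,h_1)$ such that $\gamma_1$ is conjugate to $g$ and $\mu_{h_1}$ corresponds to $\mu_T$.

Fix $(\gamma_0,h)$ as in the statement. For all $\delta'$ in the stable class of $\gamma_0$, choose the $\mu_T$ which corresponds to $\mu_h$. The map $\delta\mapsto\delta[\mu_h]$ is a bijection between the classes in $G(\Q_p)$ and in $G_b(\Q_p)$ belonging to this stable class.

The homomorphism $h_1$ is now determined by $\gamma_1$. It lies in $\mathbf X$ if and only if $\gamma_1$ is $\bG(\R)$-conjugate to $\gamma_0$. One direction is clear. For the other, we may assume $h_1=h$. Then $\gamma_1$ and $\gamma_0$ are geometrically conjugate in the centralizer of $h$. This is a compact connected group, so they are conjugate in it.

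The stable class of $\gamma_0$ therefore contributes
\[
\frac{\tau(\bT)}{\vol\bT(\R)}\sum_{\gamma_1}O_{\gamma_1[\mu_h]}(f')\,O_{\gamma_1}(f^v),
\]
where $\gamma_1$ runs over the rational classes in it which are $\bG(\R)$-conjugate to $\gamma_0$. Fourier inversion on $\fK(\bT)$, as in \cite[\S9]{Kot86} and \cite{Lan83}, gives the stated formula with
\[
A_\kappa=\sum_\delta\kappa(\inv(\gamma_0,\delta))\,O_{\delta[\mu_h]}(f').
\]
Finally, $\inv_b(\gamma_0,\delta[\mu_h])=\inv(\gamma_0,\delta)-\mu_h$.
\end{proof}

\section{Endoscopy and automorphic representations}

\subsection{Local transfer}\label{transfer}
Let $(G,\mu)$ be classical. Every elliptic endoscopic datum of $G$ admits an embedding $\eta$. For simply connected groups this is \cite[Proposition 1]{Lan79}, and for $SO_N$ the embedding is the obvious one. It lifts from $G_{\rm der}$ to $G$ by \cite[Lemma 4]{Lan79}. The same holds over number fields.

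Let $\gamma\in H(\Q_p)$ be strongly $G$-regular elliptic. Let $\delta\in G(\Q_p)$ be an image of $\gamma$, with centralizer $T$, and let $\kappa\in\widehat T^\Gamma$ be the image of $s$. A transfer $f^H$ of $f$ satisfies $SO_\gamma(f^H)=\Delta(\gamma,\delta)O^\kappa_\delta(f)$. The transfer factor for $G_b$ is normalized by
\[
SO_\gamma(f'^H)=\Delta(\gamma,\delta)\,O_\delta^\kappa(f').
\]
For $s^2=1$ this is the normalization of \cite{Kal,HKW}, whatever sign is chosen for the invariants.

Let $z_{s,w}$ be the element of the Bernstein centre of $H(\Q_p)$ defined by the function $\varphi\mapsto\tr r(s\cdot\eta\varphi(w))$ on the parameters of $H$. For $f\in\cC(G)$, put
\[
Q_w(f,\delta,\kappa)=\Delta(\gamma,\delta)^{-1}SO_\gamma(z_{s,w}f^H).
\]

\begin{lem}\label{invariance}
This number depends only on $w$, $f$, $\delta$ and $\kappa$. For $z\in Z(\widehat G)^\Gamma$ we have $Q_w(f,\delta,z\kappa)=\mu(z)^{-1}Q_w(f,\delta,\kappa)$.
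\end{lem}

\begin{proof}
The Fargues--Scholze centre preserves the functions whose stable orbital integrals vanish \cite{Han}. So the choice of $f^H$ does not matter. The pair $(\delta,\kappa)$ determines $(H,s,\gamma)$ up to isomorphism and stable conjugacy, and it determines $\eta$ up to a cocycle with values in $Z(\widehat H)$. Changing $\eta$ by such a cocycle multiplies $\Delta$ and $f^H$ by the associated character $\chi$. It replaces the function $\tau\mapsto z_{s,w}(\tau)$ by $\tau\mapsto z_{s,w}(\tau\otimes\chi)$. Hence $z_{s,w}f^H$ is also multiplied by $\chi$, and the quotient does not change. The last assertion holds because $r(z)=\mu(z)^{-1}$.
\end{proof}

A test function is \emph{supercuspidal} if it lies in the sum of the supercuspidal Bernstein components. We say that $f\in\cC(G)$ is \emph{of supercuspidal type} if it has a supercuspidal transfer to every elliptic endoscopic group.

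\begin{lem}\label{type}
If $\pi$ is endoscopically cuspidal, every function in its Bernstein component is of supercuspidal type.
\end{lem}

\begin{proof}
After twisting, we may assume that $\pi$ and the embeddings $\eta$ are unitary. Write $\Theta_\pi$ as a sum of transfers of stable combinations $S_j$ of supercuspidal characters of groups $H_j$. After projecting onto a character of the split centre, these characters are unitary too.

The component is spanned by functions $f=a\cdot c$. Here $c$ is a matrix coefficient of $\pi^\vee$, and $a$ is a finitely supported function on the lattice $G(\Q_p)/G(\Q_p)^1$. Such an $f$ is cuspidal, and its elliptic orbital integrals are proportional to $a\overline{\Theta_\pi}$. Apply the orthogonality relations for transfer factors \cite[\S\S2--3]{Art96}. They show that the stable orbital integrals of $f^H$ are linear combinations of those of functions with orbital integrals
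\[
a\cdot\chi_\alpha\cdot\overline{S_j\circ\alpha},
\]
where $\alpha:H\to H_j$ is an isomorphism of endoscopic data and $\chi_\alpha$ is a character. Truncated matrix coefficients of supercuspidal representations of $H(\Q_p)$ provide such functions.
\end{proof}

\subsection{Trace formulas}
For a quasi-split group $\bH$ over $\Q$, let $ST^\bH$ be the elliptic part of the stable trace formula. Its strongly regular terms are $\tau(\bH)SO_\gamma$. Suppose that $\bH(\R)$ has a compact maximal torus $T(\R)$. For an algebraic representation $\xi$, let $f_\xi$ be a stable cuspidal function on $\bH(\R)$ with $SO_\gamma(f_\xi)=\tr\xi(\gamma)/\vol T(\R)$ for regular $\gamma\in T(\R)$.

\begin{thm}[{\cite[Theorem 1]{KSZ}, with the test functions of \cite[\S7]{Kot90}}]\label{ksz}
Let $(\bG,\mathbf X)$ be as in \S\ref{shimura}, and fix $f$. For almost all primes $q$, and for $x$ a sufficiently high power of a geometric Frobenius element of $\bE$ above $q$,
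\[
L(x,f)=\sum_{(\bH,s,\eta)}\frac{\tau(\bG)}{\tau(\bH)\,|\Out(\bH,s,\eta)|}\,ST^\bH\big(f^{H,q}\,h_x\,f_\infty^H\big).
\]
The sum is over a finite set of elliptic endoscopic data which does not depend on $q$. The function $f^{H,q}$ is a transfer of $f$ away from $q$. The function $h_x$ is spherical, and for unramified $\tau$,
\[
\tr\tau(h_x)=|x|^{-d/2}\tr r(s\cdot\eta\varphi_\tau(x)).
\]
The function $f_\infty^H$ is zero unless $\bH(\R)$ has a compact maximal torus. It is a linear combination of functions $f_{\xi'}$, and
\begin{equation}\label{infty}
SO_\gamma(f_\infty^H)=\mu_h(\kappa)\,\Delta_\infty(\gamma,\gamma_0)\,\frac{\tr\xi(\gamma_0)}{\vol\bT(\R)}
\end{equation}
if $\gamma_0\in\bT(\R)$ is a strongly regular elliptic image of $\gamma$ and $h\in\mathbf X$ factors through $\bT$.
\end{thm}

We have omitted the $z$-extensions of \cite{KSZ}, since every datum which contributes below has an embedding $\eta$. Some conventions replace $s$ by $s^{-1}$. This does not affect us, because we use the exact formula only for a datum with $s^2=1$, and only its shape for the others.

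Let $u$ be a prime at which the centre of a given group is anisotropic, and let $\EP$ be the Euler--Poincar\'e measure there \cite{Kot88}. It is cuspidal, and its regular elliptic orbital integrals are the inverse volumes of the centralizers. We consider twists $\chi\EP$ by characters $\chi$ attached to cocycles in the centre of the dual group. Such functions transfer to each other between inner forms. Their orbital integrals are constant on stable classes, so their transfers to all proper endoscopic groups vanish.

Let $\bJ$ be a group with $\bJ(\R)$ compact, and $\bJ^*$ its quasi-split form. Let $\cA(\bJ,\xi)$ be the space of automorphic forms of weight $\xi$. If $f_u=\chi\EP$, the stabilization of the elliptic terms \cite{Kot86,Lab} reads
\begin{equation}\label{simple}
\tr\big(f\mid\cA(\bJ,\xi)\big)=ST^{\bJ^*}(f^*f_\xi),
\end{equation}
where $f^*$ is a transfer of $f$.

\subsection{Local--global compatibility}
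Let $\bF$ and $v$ be as in \S\ref{shimura}. Let $\bJ=\Res_{\bF/\Q}\bJ_0$ be such that $\bJ(\R)$ is compact, $\bJ_{0,v}$ is quasi-split, and the centre is anisotropic at a prime $u\ne p,\ell$. Let $\nu$ be a minuscule cocharacter of $\bJ$, trivial outside the factor given by $\bF\subset\Qb$. Write $\bE(\nu)$ for its reflex field, $r_\nu$ for the associated representation, and $d_\nu=\langle2\rho_\bJ,\nu\rangle$.

Let $\bN\subset\bJ$ be generated by the connected centre and by the $\Q$-simple factors of $\bJ_{\rm der}$ on whose adjoint quotient $\nu$ is non-trivial. Twist $\bN_\R$ by $\nu(-1)$. The map $z\mapsto\nu(\bar z/z)$ defines a Shimura datum on every inner form of $\bN$ with this real form. We say that $\nu$ is \emph{of abelian type} if these data are.

\begin{prop}\label{galois}
Let $\nu$ be of abelian type. Let $\Pi$ be an automorphic representation of $\bJ$ such that $\Pi_v$ is supercuspidal and $\tr\Pi_u(\chi\EP)\neq0$. There is a continuous function $R_{\Pi,\nu}:\Gal(\Qb/\bE(\nu))\to\Lambda$ such that:
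\begin{enumerate}
\item[(1)] $R_{\Pi,\nu}(x)=|x|^{-d_\nu/2}\tr r_\nu(\varphi_{\Pi_q}(x))$ for almost all $q$ and all sufficiently high powers $x$ of Frobenius elements above $q$;
\item[(2)] $R_{\Pi,\nu}(w)=|w|^{-d_\nu/2}\tr r_\nu(\varphi_{\Pi_v}(w))$ for all $w\in W_{\Q_p}$ which fix $\bE(\nu)$.
\end{enumerate}
\end{prop}

A statement of this kind is used in \cite[\S1.3]{DHKZ2} under a multiplicity one hypothesis, which we do not make.

\begin{proof}
First, $\Pi_u$ is the Steinberg representation twisted by $\chi^{-1}$. Indeed, by Casselman's theorem \cite[XI.3]{BW}, the only other possibility is that $\Pi_u$ is trivial on an isotropic simple factor of the simply connected cover. By strong approximation, $\Pi$ would then be trivial on the adelic points of a $\Q$-simple factor of this cover. That factor is isotropic at $v$, which contradicts supercuspidality.

Next we reduce to $\bJ=\bN$. Restriction of automorphic forms gives an automorphic representation of $\bN$ whose local components occur in the restrictions of those of $\Pi$. It is supercuspidal at $v$ and twisted Steinberg at $u$. Its parameters are the images of those of $\Pi$. To see this, apply \S\ref{hecke}(b) to the isogeny onto $\bJ$ from the product of $\bN$ and the remaining simple factors. Since $r_\nu$ factors through the dual of $\bN$, we may assume $\bJ=\bN$.

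Let $\bN'$ be an inner form which carries the Shimura datum and agrees with $\bN$ at all finite primes other than $u$ \cite[\S2]{Kot86}. Let $\xi$ be the weight of $\Pi$. Let $c$ be its system of Hecke eigenvalues outside a finite set of primes. Take $f^v$ equal to $\chi\EP$ at $u$, and elsewhere to the unit measure of a compact open subgroup fixing a vector of $\Pi$. Let $A_c(f_v)$ be the trace of $f_vf^v$ on the $c$-part of $\cA(\bN,\xi)$. Define $L_c(x,f_v)$ in the same way from the Shimura variety of $\bN'$.

The form $A_c$ is a locally finite linear combination of characters, and it is stable by \eqref{simple}. By the first paragraph, all automorphic representations which are supercuspidal at $v$ contribute to it with the same sign. So $\Pi_v$ has a non-zero coefficient in $A_c$.

In Theorem \ref{ksz} for $\bN'$, only the principal datum contributes. Compare this with \eqref{simple}, and separate the finitely many eigensystems of a given level by spherical Hecke operators. For each $f_v$, almost all $q$, and high powers $x$ of Frobenius above $q$, we obtain
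\[
L_c(x,f_v)=A_c(f_v)\,|x|^{-d_\nu/2}\tr r_\nu(\varphi_{\Pi_q}(x)).
\]
Choose $f_v$ with $A_c(f_v)\ne0$, and define $R=L_c(\,\cdot\,,f_v)/A_c(f_v)$. This proves (1). By Chebotarev's theorem the elements $x$ above are dense. Hence
\[
L_c(x,f_v)=A_c(f_v)R(x)
\]
for all $x$ and all $f_v$. Both sides of (1) are sums of geometric progressions in the exponent of Frobenius. So (1) also holds for the exponent $0$, and $R(1)=n=\dim r_\nu$.

Let $X$ be the linear form given by the trace on the $c$-part of $H^*(Y,\mathcal L_\xi)$, with the same $f^v$. Put $\lambda=|w|^{d_\nu/2}R(w)$. Proposition \ref{basic}, applied to $1$ and to $w$, gives on cuspidal functions
\[
T_{r_\nu}X=(-1)^{d_\nu}nA_c,\qquad T_wX=(-1)^{d_\nu}\lambda A_c.
\]
By Proposition \ref{eigen}, $(z_w-\lambda)^{n!}A_c$ vanishes on cuspidal functions. These include all functions in the Bernstein component of $\Pi_v$. By linear independence of characters, $z_w(\Pi_v)=\lambda$, which is (2).
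\end{proof}

\subsection{Application to endoscopic groups}
Let $(\bG,\mathbf X)$ be as in \S\ref{shimura}. Assume that $(\bG_0,\mu)$ satisfies over $\bF$ the conditions which define a classical datum. Let $(\bH,s,\eta)$ be an elliptic endoscopic datum such that $\bH(\R)$ has a compact maximal torus. Let $\bJ$ be an inner form of $\bH$ as in the previous subsection. Since $r$ is minuscule, its restriction to $\widehat\bH$ is a multiplicity free sum $\bigoplus_{\nu\in\Omega}r_\nu$ of minuscule representations.

\begin{lem}\label{abelian}
Every $\nu\in\Omega$ is of abelian type.
\end{lem}

\begin{proof}
We use Deligne's classification \cite[2.3.8--2.3.13]{Del}. Factors of type $A$, $B$ or $C$ impose no condition. For a $\Q$-simple factor of type $D_m$, $m\geq4$, it suffices to have a Galois-stable choice of vector nodes for which one of the following holds. Either all non-trivial components of $\nu$ are of vector type, or they are all of half-spin type and the kernel of each $Spin_{2m}\to SO_{2m}$ maps trivially to the group.

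A factor $D_m$ of $\widehat\bH$ lies in an orthogonal factor of $\widehat\bG$. In the standard coordinates it consists of the roots $\pm e_i\pm e_j$, with $i,j$ in a set of $m$ indices. The Galois action for $\bH$ differs from that for $\bG$ by elements of the Weyl group. It therefore acts on the $e_i$ by signed permutations, and this gives the vector nodes.

The weight $\nu$ is a Weyl conjugate of $-\mu$. If $G_i$ is of vector type, the components of $\nu$ are $0$ or $\pm e_j$, and we are in the first case. Otherwise $G_i$ is a form of $Sp_N$ or $SO_N$, and the components are $0$ or $(\pm\frac12,\dots,\pm\frac12)$. The $e_j$ are then cocharacters of $\bG$, hence of $\bH$. So the kernel in question maps trivially, and we are in the second case.
\end{proof}

\begin{prop}\label{endo}
Let $\Pi$ be as in Proposition \ref{galois}. There is a continuous function on $\Gal(\Qb/\bE)$ whose value is
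\[
|x|^{-d/2}\tr r(s\cdot\eta\varphi_{\Pi_q}(x))
\]
at high powers $x$ of Frobenius above almost all $q$, and is $|w|^{-d/2}z_{s,w}(\Pi_v)$ at every $w\in W_E$.
\end{prop}

\begin{proof}
The group $W_\bE$ permutes $\Omega$, and the stabilizer of $\nu$ is the Weil group of $\bE_\nu=\bE\,\bE(\nu)$. The group $\widehat\bH\rtimes W_{\bE_\nu}$ acts on the summand indexed by $\nu$ through $r_\nu\otimes\chi_\nu$, for a character $\chi_\nu$ of $W_{\bE_\nu}$. Hence, for every local parameter $\varphi$,
\begin{equation}\label{branch}
\tr r(s\cdot\eta\varphi(x))=\sum_{x\nu=\nu}\nu(s)\,\chi_\nu(x)\tr r_\nu(\varphi(x)).
\end{equation}

We claim that $\psi_\nu=\chi_\nu|\cdot|^{(d_\nu-d)/2}$ is an algebraic Hecke character. On $\C^\times\subset W_\R$ we have $\eta(z)=z^\lambda\bar z^{\lambda'}\rtimes z$, with $\lambda$ and $\lambda'$ central in $\widehat\bH$. A very regular discrete parameter of $\bH(\R)$ gives, through $\eta$, a discrete parameter of $\bG(\R)$. For a group with a compact maximal torus $T$, a discrete parameter restricts to $(z/\bar z)^a$, with $a\in\rho+X^*(T)$. Therefore
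\[
\lambda'=-\lambda,\qquad\lambda\in\rho_\bG-\rho_\bH+X^*(T).
\]
At an archimedean place, $\chi_\nu$ restricts to $(z/\bar z)^{\langle\lambda,\nu'\rangle}$ for a Galois conjugate $\nu'$ of $\nu$. Modulo $2$ we have $\langle2\rho_\bG,\nu'\rangle\equiv d$ and $\langle2\rho_\bH,\nu'\rangle\equiv d_\nu$. So the exponents of $\psi_\nu$ are integers, as claimed.

Thus $\psi_\nu$ defines a continuous $\ell$-adic Galois character, with the same restrictions to the local Weil groups away from $\ell$. By \eqref{branch}, Lemma \ref{abelian} and Proposition \ref{galois}, the function
\[
x\longmapsto\sum_{x\nu=\nu}\nu(s)\,\psi_\nu(x)\,R_{\Pi,\nu}(x)
\]
has the required values.
\end{proof}

\section{The Kottwitz conjecture}

\subsection{An identity of orbital integrals}
Theorems A and B will follow from the next result.

\begin{thm}\label{main}
Let $(G,\mu)$ be classical and $f\in\cC(G)$ of supercuspidal type. Let $\delta\in G(\Q_p)$ be strongly regular elliptic with centralizer $T$, and let $\kappa\in\widehat T^\Gamma$ satisfy $\kappa^2=1$. Then, for all $w\in W_E$,
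\[
O_\delta^\kappa(T_w^*f)=(-1)^d\,Q_w(f,\delta,\kappa).
\]
Equivalently, for every elliptic datum $(H,s,\eta)$ with $s^2=1$, the function $(-1)^dz_{s,w}f^H$ is a transfer of $T_w^*f$.
\end{thm}

For $w=1$ this agrees with the formula of \cite{HKW}.

\subsection{Proof of the identity}
Fix $f$, $w$ and $(H,s,\eta)$, and let $\gamma\in H(\Q_p)$ give rise to $(\delta,\kappa)$. After multiplication by $\Delta(\gamma,\delta)$, both sides are locally constant functions of $\gamma$. So we may move $\gamma$ slightly. There are four steps.

\medskip\noindent\textbf{Step 1: Globalizing the groups.}
Let $L/\Q_p$ be a finite Galois extension which splits $G$ and $H$, with group $\Gamma_0$. By Krasner's lemma there is a totally real Galois number field with completion $L$. Start from its decomposition field, and adjoin to both fields a linearly disjoint real quadratic field in which $p$ splits. We obtain a totally real Galois extension $\bL/\bF$ with group $\Gamma_0$, where $\bF\neq\Q$. It has the completion $L/\Q_p$ at $v$ and at a second place $v_1$. Let $\mathcal K$ be an imaginary quadratic field in which $p$ splits. Then $\Gal(\bL\mathcal K/\bF)=\Gamma_0\times\{1,c\}$.

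The group $\Gamma_0$ acts on the based root data of $G$ and $H$. Let $c$ act on them by $-w_0^G$ and $-w_0^H$, where $w_0$ is the longest Weyl element. These involutions commute with $\Gamma_0$, and they differ by an element of the Weyl group of $G$. Moreover $-w_0^H$ sends $s$ to $s^{-1}=s$. We thus obtain quasi-split groups over $\bF$, and an elliptic endoscopic datum with Galois-invariant $s$. Let $\bG^*$ and $(\bH,s,\eta)$ be their Weil restrictions to $\Q$. By Lemma \ref{invariance}, we may replace the local $\eta$ by the component at $v$ of the global one. Both groups have compact inner forms over $\R$.

Choose two large primes $u\neq u'$, different from $p$ and $\ell$, which split completely in $\bL$ and are inert in $\mathcal K$. The datum is unramified at these primes, and the centres of $\bG^*$ and $\bH$ are anisotropic there. By \cite[\S2]{Kot86} there is an inner form $\bG$ of $\bG^*$ with the following properties:
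\begin{enumerate}
\item[$\bullet$] it is $G$ at $v$;
\item[$\bullet$] over $\R$ it is the twist of the compact form by $\mu(-1)$;
\item[$\bullet$] it is quasi-split at all other finite places not above $u'$.
\end{enumerate}
The map $z\mapsto\mu(z/\bar z)$ defines a Shimura datum on $\bG$. It is of abelian type by the criterion recalled in the proof of Lemma \ref{abelian}. We take $\xi=1$.

\medskip\noindent\textbf{Step 2: Choosing the test function.}
At $u$, transfer identifies the cuspidal functions with the direct sum, over the elliptic endoscopic data, of the $\Out$-invariant stable cuspidal functions \cite[Proposition 3.5]{Art96}. Choose $f_u$ whose transfer to $\bH_u$ is the $\Out$-average of $\EP$, and whose other transfers vanish. All transfers of $f_u$ are then linear combinations of functions $\chi\EP$.

The group $\Out$ acts by pinned automorphisms, followed by multiplication by constant multiples of characters. By the fundamental lemma, the unit measure of $\bH(\Z_u)$ is invariant, so these multipliers equal $1$ on $\bH(\Z_u)$. Hence $f_u^H$ has non-zero stable orbital integrals at the regular elliptic elements of $\bH(\Z_u)$.

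The group $\bH$ satisfies weak approximation at the set formed by $v$ and the places above $u$, $u'$ and $\infty$. Indeed, the defect is dual to a group of cohomology classes of $\Gal(\bL\mathcal K/\bF)$ which are locally trivial outside this set, modulo those which are locally trivial everywhere \cite[\S9]{CT}. Each decomposition group in the set is cyclic or equal to that of $v_1$, so it also occurs outside the set.

We may therefore assume that $\gamma$ is the component at $v$ of an element $\gamma_H\in\bH(\Q)$ which is elliptic at $u$, $u'$ and $\infty$, and lies in $\bH(\Z_u)$. It has an image in $\bG$ at every place, because it is elliptic wherever $\bG$ is not quasi-split. Let $\bT$ be its centralizer. Since $\bT$ is elliptic at $u'$, the group $\fK(\bT)$ embeds into its local analogue at $u'$. So the obstruction to a global image \cite{Lan83} can be removed by changing the image at $u'$. Let $\gamma_0\in\bG(\Q)$ be an image of $\gamma_H$. We regard $\bT$ as its centralizer, write $\kappa\in\widehat\bT$ for the image of $s$, and choose $h\in\mathbf X$ factoring through $\bT_\R$.

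Take $f_v=f$. At the finite places away from $v$, $u$ and $u'$, choose functions with non-zero $\kappa$-orbital integral at $\gamma_0$, almost all equal to the unit. Choose $f_{u'}$ supported in a small strongly regular neighbourhood of the stable class of $\gamma_0$. We prescribe its orbital integrals on that class so that, for $\kappa'\in\fK(\bT)$,
\[
O^{\kappa'}_{\gamma_0}(f_{u'})\ne0\iff\kappa'=\kappa.
\]
Let $f^v$ be the product of these functions and $f_u$. Then $O^\kappa_{\gamma_0}(f^v)\ne0$.

\medskip\noindent\textbf{Step 3: From Frobenius elements to $w$.}
Let $(\bH_i,s_i,\eta_i)$ be the data occurring in Theorem \ref{ksz}, and $\iota_i$ their coefficients. They are unramified outside a fixed finite set of primes. So they belong to a finite list which does not change when we shrink the support of $f_{u'}$. We may discard those for which a local transfer vanishes. For the others, $\bH_i(\R)$ has a compact maximal torus, and the centre of $\bH_i$ is anisotropic at $u$. By hypothesis we can choose $f_v^{H_i}$ supercuspidal.

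Let $\bJ_i$ be an inner form of $\bH_i$ which is compact at infinity and agrees with $\bH_i$ at all finite primes other than $u$. By \eqref{simple}, Theorem \ref{ksz} becomes a finite sum
\[
L(x,f_vf^v)=\sum_i\sum_\Pi a_\Pi\,\tr\Pi_v(f_v^{H_i})\,|x|^{-d/2}\tr r(s_i\cdot\eta_i\varphi_{\Pi_q}(x)).
\]
Here $\Pi$ runs over automorphic representations of $\bJ_i$ which satisfy the hypotheses of Proposition \ref{galois}. The numbers $a_\Pi$ do not depend on $q$, $x$ or $f_v^{H_i}$.

By Proposition \ref{endo}, each term extends to a continuous function of $x\in\Gal(\Qb/\bE)$. By density, the equality holds for every $x$. At $x=w$, the effect on the right side is to replace $f_v^{H_i}$ by $|w|^{-d/2}z_{s_i,w}f_v^{H_i}$. Applying \eqref{simple} in the other direction, we get
\begin{equation}\label{atw}
L(w,f_vf^v)=|w|^{-d/2}\sum_i\iota_i\,ST^{\bH_i}\big((z_{s_i,w}f_v^{H_i})\,f^{v,H_i}f_\infty^{H_i}\big).
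\end{equation}

\medskip\noindent\textbf{Step 4: End of the proof.}
We compare \eqref{atw} with Propositions \ref{basic} and \ref{count}. In both expressions, the contributing classes give rational points of the affine variety of semisimple classes of $\bG$. These points lie in a fixed compact set of adelic points, so they are finite in number. We shrink the support of $f_{u'}$ until only the class of $\gamma_0$ remains. Then the two propositions give
\begin{equation}\label{left}
L(w,f_vf^v)=(-1)^dB\,O^\kappa_{\gamma_0}(T_w^*f),
\end{equation}
where
\[
B=|w|^{-d/2}\,\frac{\tau(\bG)}{\vol\bT(\R)}\,\mu_h(\kappa)\,O^\kappa_{\gamma_0}(f^v)\ne0.
\]

In \eqref{atw}, the stable classes above $\gamma_0$ are grouped according to the elements of $\fK(\bT)$. Each element comes from one datum, and from exactly $|\Out|$ stable classes in it \cite[Lemma 9.7]{Kot86}. By the choice of $f_{u'}$, only $\kappa$ contributes, and its datum is $\bH$.

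Consider one of the corresponding classes in $\bH(\Q)$. It sends $s$ to $z\kappa$, for a Galois-invariant $z\in Z(\widehat\bG)$. By \eqref{infty} and the product formula for transfer factors, its stable orbital integral is
\[
\frac{\mu_h(z\kappa)}{\vol\bT(\R)}\,O^\kappa_{\gamma_0}(f^v)\,Q_w(f,\gamma_0,z\kappa).
\]
By Lemma \ref{invariance} this does not depend on $z$. Hence
\[
L(w,f_vf^v)=B\,Q_w(f,\gamma_0,\kappa).
\]
Comparison with \eqref{left} proves the identity at $\gamma_0$. Passing to a stable conjugate multiplies both sides by the same sign, so it also holds at $\delta$.\qed

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem A]
Choose $f$ in the Bernstein component of $\pi$ with $\tr\pi(f)=1$, and with trace zero on the other constituents of $\pi_S$ and of $\Mant(\rho_S)$. It is of supercuspidal type by Lemma \ref{type}. Both $f$ and $T_w^*f$ are cuspidal. So Theorem \ref{main} gives
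\[
m_w(\rho_S,\pi)=\tr\rho_S(T_w^*f)=S\big((T_w^*f)^H\big)=(-1)^dS(z_{s,w}f^H).
\]
The element $z_{s,w}$ acts on every constituent of $S$ by $\tr r(s\cdot\eta\varphi_H(w))$. Finally, $S(f^H)=\tr\pi_S(f)=[\pi_S:\pi]$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The labels are normalized so that $Z(\widehat G)^\Gamma$ acts on $\tau_\pi^\vee\otimes\tau_\rho$ and on $r$ by the same character. The opposite convention dualizes all labels, and does not change their traces at elements of order $2$.

Every $s\in S_\varphi$ lies in $\widehat T^\Gamma$ for an elliptic maximal torus $T$ of $H_s$. By (Q), every coset of $Z(\widehat G)^\Gamma$ in $S_\varphi$ therefore contains an element $s$ with $s^2=1$. For such $s$, let $S$ be the stable character of $\varphi_s$. The character identities allow us to take
\[
\pi_S=e(G)\sum_\pi\tr\tau_\pi(s)\,\pi,\qquad\rho_S=e(G_b)\sum_\rho\tr\tau_\rho(s)\,\rho,
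\]
where $e$ is the Kottwitz sign. By orthogonality of characters, every $\pi\in\Pi_\varphi(G)$ is a linear combination of the $\pi_S$. So it is endoscopically cuspidal.

We have $e(G)e(G_b)=(-1)^d$ by \cite[Appendix A]{HKW}. Theorem A and (ii) now give
\[
\sum_\rho\tr\tau_\rho(s)\,m_w(\rho,\pi)=\tr\tau_\pi(s)\,\tr r(s\,\varphi(w)).
\]
Both sides transform in the same way under $Z(\widehat G)^\Gamma$, so this holds for all $s\in S_\varphi$. Hence $m_w(\rho,\pi)$ is the trace of $w$ on $\Hom_{S_\varphi}(\tau_\rho,\tau_\pi\otimes r\circ\varphi)$, which proves the first assertion. The second follows because Hecke operators preserve Fargues--Scholze parameters.
\end{proof}

It remains to check the examples given in the introduction.

\begin{lem}\label{Q}
Condition {\rm(Q)} holds for inner forms of Weil restrictions of general linear, unitary, special orthogonal and $GSpin$ groups, and for the connected similitude groups of simple PEL data.
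\end{lem}

\begin{proof}
The condition is unchanged by inner twisting and Weil restriction. For $GL_N$ we have $\widehat T^\Gamma=Z(\widehat G)^\Gamma$. In a unitary, symplectic or special orthogonal group, an elliptic maximal torus $T_1$ is a product of Weil restrictions of norm one tori of quadratic extensions. So $\widehat T_1^\Gamma$ is killed by $2$.

For a similitude group, $T$ is an extension of an induced torus by such a $T_1$. The square of any $\kappa\in\widehat T^\Gamma$ then lies in a subtorus of $Z(\widehat G)^\Gamma$. Dividing $\kappa$ by a square root of $\kappa^2$ in this subtorus gives an element of order at most $2$.

For $GSpin_N$, the torus $T$ is an extension of $T_1$ by $\mathbb G_m$. The central torus dual to the spinor norm is $\Gamma$-invariant and maps onto $\widehat{\mathbb G}_m$. Together with $\widehat T_1^\Gamma$ it generates $\widehat T^\Gamma$.
\end{proof}

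\end{document}
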